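# A polynomial-time approximation scheme for minimum-energy broadcast and range assignment in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given n points in the plane, we must assign transmission ranges r(p) of minimum total energy Σ r(p)^α so that the network supports broadcast from a source, is strongly connected, or is connected by two-way links. All three problems are NP-hard in the plane and APX-hard in three dimensions. The best known approximation ratios in the plane were 4.2, 1.85 and 1.5+ε, respectively. We give a deterministic polynomial-time approximation scheme for each of them, for every fixed α ≥ 2.

## 1. Introduction

Let P be a set of n ≥ 2 points in the plane, called *sites*. A range assignment r : P → [0,∞) has cost Σ r(p)^α. It defines a digraph with an arc p→q whenever |pq| ≤ r(p). We minimize the cost under one of three requirements.

- **Broadcast:** a given source p₀ reaches every site.
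- **Strong connectivity:** every site reaches every site.
- **Symmetric connectivity:** the pairs joined by arcs in both directions form a connected graph on P.

All three problems are NP-hard in ℝ² and APX-hard in ℝ³ for every α > 1 (Clementi et al. [12, 13], Fuchs [17]). These results leave open whether the planar problems admit a polynomial-time approximation scheme (PTAS). To my knowledge, the best previous guarantees in the plane for α ≥ 2 are as follows.

| Problem | Minimum spanning tree heuristic | Best previous ratio |
|---|---|---|
| Broadcast | 6 (Ambühl [3]) | 2 + 2 ln 3 ≈ 4.2 (Caragiannis, Flammini, Moscardelli [10]) |
| Strong connectivity | 2 (Kirousis et al. [20]) | 1.85 (Călinescu [9]) |
| Symmetric connectivity | 2 | 1.5 + ε (Grandoni [18]), improving 5/3 + ε [1] |

The bounds in the last two rows hold for arbitrary symmetric costs.

**Theorem.** *Fix α ≥ 2 and ε > 0. For each of the three problems in the Euclidean plane, a deterministic polynomial-time algorithm finds a feasible assignment of cost at most (1+ε)·OPT.*

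No assumption is made on the density or spread of P. The running time is n^{f(ε,α)} for a rapidly growing function f. The case α < 2 is not covered.

**Approach and credit.** The starting point is the exchange argument of de Berg, Bodlaender and Kisfaludi-Bak [6] for unit-range broadcast in a wide strip. They replace the part of a solution inside a window by a spanning tree of grid cells, at a cost proportional to the window's area. This leaves a small interface for a dynamic program over connectivity patterns. We make this replacement at all scales at once, using a quadtree in place of the grid (Lemma 2).

Arbitrary ranges raise two new obstacles.

1. The potentially useful disks can have total cost far above OPT. We show that representatives of total cost O_ε(log n)·OPT suffice (Lemma 4).
2. A large disk interacts with arbitrarily many small ones, so the problem does not live on a planar graph. We route these interactions along the quadtree lines with bounded congestion, and obtain treewidth O_ε(log n) after cheap contractions (Lemmas 5–7).

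We also use shifted quadtrees [4, 15], layering and contraction [5, 22], and Clarkson–Shor sampling [11]. The combination of logarithmic lightness with a single-exponential treewidth algorithm appears in [14]. Kisfaludi-Bak and Marx [21] recently used contraction to obtain schemes for Steiner tree and subset TSP on intersection graphs of fat objects. Their objects must have similar sizes.

## 2. Preliminaries

Constants in O(·) depend only on α. Those in O_ε(·) may also depend on ε. We prove the ratio 1+O(ε), which suffices. We count arithmetic operations on reals. For rational α and rational input, polynomial precision is enough, since the weight thresholds below tolerate constant-factor errors and node costs can be rounded up by a factor 1+ε.

A *link* is a pair of sites pq, with weight w(pq) = |pq|^α. *Installing* it means raising both ranges to at least |pq|, which costs at most 2w(pq). Let T be a Euclidean minimum spanning tree of P, and let W = w(T). For the two connectivity problems, let p₀ be any site.

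### Cited results

**(F1)** [3] If a finite set lies in a disk of radius r and contains its center, its Euclidean minimum spanning tree satisfies Σ|e|² ≤ 6r². Its edges have length at most r, so also Σ|e|^α ≤ 6r^α.

**(F2)** [2] In a connected edge-weighted planar graph one can find in polynomial time a spanning subgraph that preserves distances within a factor 3 and has weight O(1) times that of a minimum spanning tree.

**(F3)** [23, 16] There is an absolute constant β with the following property. For every edge-weighted planar graph and every Δ > 0, there is a random vertex partition in which vertices of the same part are at distance at most Δ and each edge e is cut with probability at most βw(e)/Δ. By splitting parts into components, we may assume that the parts are connected.

**(F4)** [7] A b-outerplanar graph has a tree decomposition of width at most 3b−1, computable in polynomial time.

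**(F5)** [8] Given a family 𝒜 of weighted partitions of a b-element set, one can find in time poly(|𝒜|, 2^b) a subfamily 𝒜′ of size at most 2^{b−1} with the following property. For every partition σ, the least weight of a member whose join with σ has one block is the same in 𝒜′ as in 𝒜.

Installing T gives a feasible solution. Conversely, applying (F1) to every disk of an optimal solution gives links that connect P. Hence, for all three problems,

$$W/6\le \mathrm{OPT}\le 2W. \tag{1}$$

### Parameters

Assume that 1/ε ≥ 10 is an integer, and put

$$K=2^{1/\varepsilon},\qquad k=\lceil\log_2(2K^2/\varepsilon^2)\rceil,\qquad \theta=2^{-k\alpha}.$$

Scale P by a power of two so that W = O_ε(n) and

$$nK/\theta\le\varepsilon W. \tag{2}$$

Put ℓ_max = 2K(2W)^{1/α}/ε. The diameter of P is at most nW^{1/α}. We may therefore translate P so that no site has an integer coordinate and P ⊂ (0,U)², where U ≥ ℓ_max is a power of two with U = O_ε(n^{3/2}). Let h = log₂(2U) = O_ε(log n).

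### Pieces of an optimal solution

Pieces are used only in the analysis. Each has a site set A, a *scale* r and a *cost* c.

- A *disk piece* has a center p ∈ P. Its set A consists of the sites within distance r of p, and c = r^α. A digraph *serves* it if p reaches all of A.
- A *tree piece* is a tree on a set A of at most K sites. Its scale is the length of its longest edge. Its cost is Σ_{p∈A} r_p^α, where r_p is the length of its longest edge at p. A digraph *serves* it if the sites of A all reach each other.

In both cases r^α ≤ c ≤ Kr^α and diam A ≤ Kr. Also, A can be connected by links of total weight at most 6c. For disks this is (F1). For trees, root the tree and charge each edge to its lower endpoint.

**Lemma 1.** *There are at most n pieces, each with r^α ≤ 2W and of total cost at most (1+ε)OPT, such that p₀ reaches every site in any digraph serving them all. For strong connectivity, every site also reaches p₀. They are tree pieces for symmetric connectivity and disk pieces otherwise.*

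*Proof.* For broadcast and strong connectivity, take the disks of positive radius in an optimal solution.

For symmetric connectivity such a decomposition is due to Althaus et al. [1]. We include a proof. Root a spanning tree τ of two-way links in an optimal solution. Then w(τ) ≤ OPT. At each vertex, list the parent edge first, if there is one, and then the child edges by nonincreasing length. Make each edge in a list the predecessor of the next. This arranges the edges of τ in a binary tree.

Mark the edges whose depth in the binary tree lies in one residue class modulo 1/ε, chosen to have weight at most εw(τ). Detach each marked edge from its predecessor. Each resulting component is a subtree of τ with fewer than K edges, and we take these subtrees as the pieces.

The list of each vertex splits into runs. The first run costs at most what the vertex pays in the optimum. Every later run starts with a marked child edge, which is the longest in that run. The total cost is thus at most OPT + εw(τ). ∎

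## 3. The mesh

Choose the *shift* (a₁,a₂) uniformly from {0,…,U−1}². Build a quadtree with root [−a₁, 2U−a₁] × [−a₂, 2U−a₂] by splitting every square that contains a site and has side at least 2. The squares that are split are called *boxes*, and there are at most nh of them. Every leaf is empty or has side 1. Write ℓ(R) for the side and z(R) for the center of a square R.

Let M° be the plane graph formed by the boundaries of the leaves, with the corners of the leaves as vertices. Since dyadic intervals are nested or have disjoint interiors, each edge e is a full side of some leaf. Give it weight w(e) = |e|^α.

The *mesh* M is obtained from M° by attaching each site, by a pendant edge of weight 1, to the center of the box of side 2 containing it. It is planar. For a vertex v, let π(v) be a site nearest to v. In particular, π(p) = p for sites.

The *cross* of a box R consists of the two segments that split it, without their four endpoints. Let X_R be the set of vertices of M° on the cross. The construction gives the following facts.

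- The sets X_R are pairwise disjoint.
- M[X_R] is a tree containing z(R), of Euclidean length at most 2ℓ(R).
- If a box R′ is a child of R, then an edge joins X_{R′} to X_R.

Consequently I_R, the union of X_{R′} over all boxes R′ ⊆ R, induces a connected subgraph in the interior of R. It contains the neighbor of every site in R.

**Lemma 2.**

(a) *The edges of M° in a closed box R form a connected graph of weight at most 4ℓ(R)^α.*

(b) *Any two sites p, q are joined by a path in M of weight O(|pq|^α+1).*

(c) *Every edge uv of M satisfies |π(u)π(v)|^α ≤ 7^α w(uv).*

*Proof.* (a) The leaves L in R tile R, and subdividing a segment does not increase its weight. So the weight is at most

$$4\sum_L\ell(L)^\alpha\le4\ell(R)^{\alpha-2}\sum_L\ell(L)^2=4\ell(R)^\alpha .$$

(b) Let ℓ be the least power of two that is at least max(2,|pq|). The closed boxes of side ℓ containing p and q intersect. Apply (a) to both.

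(c) If uv is a side of a leaf L, then the parent of L contains a site. Thus u and v are each within 3ℓ(L) of P, and |π(u)π(v)| ≤ 7ℓ(L). For a pendant edge the distance is at most 2√2. ∎

**Lemma 3.** *One can compute a connected subgraph H ⊆ M that contains P and has w(H) = O(W), with the following property. For every set E of links, some subgraph of H of weight O(w(E)+n) connects the two ends of each link in E.*

*Proof.* The Gabriel graph joins p and q if the closed disk with diameter pq contains no other site. It is planar and contains T. If that disk does contain another site x, then px and xq are both shorter than pq, and w(px)+w(xq) ≤ w(pq) because α ≥ 2. By induction on length, every link can be replaced by a Gabriel path of no greater weight.

Apply (F2) to the Gabriel graph. Replace each of the O(n) resulting edges by a path from Lemma 2(b), and let H be the union of these paths. Then w(H) = O(W+n) = O(W). The links of E can be routed through a set of spanner edges of total weight at most 3w(E). The corresponding mesh paths have total weight O(w(E)+n). ∎

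## 4. Few windows suffice

A *window* is a box Q with 2^{k+1} ≤ ℓ(Q) ≤ ℓ_max. Its *cells* are the boxes of side s = 2^{−k}ℓ(Q) inside it. Thus cells are nonempty, s ≥ 2 and s^α = θℓ(Q)^α. Fix a site rep(S) in every box S.

For a site p, let μ(p) be the total weight of the edges of T at p. For a region, let μ be the sum over its sites, so that μ(P) = 2W. A window Q is *heavy* if μ(Q) ≥ θℓ(Q)^α, and *light* otherwise. The maximal heavy windows have disjoint interiors, so

$$\sum_{Q\text{ maximal heavy}}\ell(Q)^\alpha\le 2W/\theta. \tag{3}$$

Light windows cannot be ignored. For example, a disk may usefully join two long, cheap chains of sites far from the place where T joins them. We show instead that only a few light windows are essentially different.

Call two windows of the same side *similar* if

- the translation taking one to the other gives a bijection S ↦ S′ between their cells, and
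- for every cell S, the weighted distance in M from rep(S) to rep(S′) is at most 3s^α.

Greedily choose a maximal family 𝒦 of pairwise dissimilar light windows. Every light window is similar to a member of 𝒦, possibly itself.

**Lemma 4.** *For every shift, κ := Σ_{Q∈𝒦} ℓ(Q)^α = O_ε(hW).*

*Proof.* Fix a side ℓ, and let 𝒦_ℓ be the members of 𝒦 with that side. We show that |𝒦_ℓ| = O_ε(1+W/ℓ^α). This suffices, because ℓ^α ≤ ℓ_max^α = O_ε(W) and there are at most h possible sides.

Apply (F3) to M° with Δ = s^α. Call a part *occupied* if it contains the neighbor of a site, and let N be the number of occupied parts. The connected graph H−P meets all of them, so

$$\mathbb E[N]\le1+\beta w(H)/s^\alpha=O_\varepsilon(1+W/\ell^\alpha).$$

For Q ∈ 𝒦_ℓ, Lemma 2(a) shows that the expected number of cut edges in the connected graph M[I_Q] is at most 4β/θ. Put t = ⌈8β/θ⌉+2, and call Q *good* if I_Q meets at most t parts. By Markov's inequality, Q is good with probability at least 1/2. It now suffices to show that, for each fixed partition, there are O_ε(N) good windows.

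Form a simple graph J on the occupied parts, joining two parts if both meet I_Q for some good Q. Fix such a witness Q for each edge. We claim that any N′ vertices of J span at most 9tN′ edges.

Sample each of these N′ parts independently with probability 1/t. Keep an edge if its ends are sampled and no other sampled part meets the set I_Q of its witness. Each edge is kept with probability at least

$$t^{-2}(1-1/t)^{t-2}\ge 1/(3t^2).$$

A kept edge is realized by a path in M[I_Q] whose interior avoids all sampled parts. Distinct kept edges have distinct witnesses, and the sets I_Q for Q ∈ 𝒦_ℓ are disjoint. Since the parts are connected, the sampled parts and kept edges form a minor of M°, which is planar. The expected number of kept edges is therefore at most 3N′/t. This proves the claim.

Hence J is 18t-degenerate and has at most 2^{18t}N nonempty cliques.

Label each of the 4^k possible cell positions of a good window. The label is "empty" if there is no cell at that position. For a cell S, it is the part containing the neighbor of rep(S). The parts used as labels form a nonempty clique of J of size at most t. So there are at most 2^{18t}N(t+1)^{4^k} = O_ε(N) labelings.

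If two windows have the same labeling, their corresponding representatives are at mesh distance at most s^α+2 ≤ 3s^α, so the windows are similar. Distinct good windows therefore have distinct labelings. ∎

Call a window *active* if it is heavy or belongs to 𝒦. Define

$$\Gamma=H\cup\bigcup_{Q\text{ active}}M[I_Q].$$

This is a connected planar graph containing P. By (3) and Lemmas 2–4,

$$w(\Gamma)=O_\varepsilon(hW). \tag{4}$$

## 5. Two cheap contractions

### Shortening the crosses

Call a box *dense* if it is contained in a heavy window, with equality allowed. The *upper boxes* of a window Q are the boxes R ⊆ Q with ℓ(R) ≥ 2^{−k}ℓ(Q). Let Y_Q be the union of their sets X_R. It induces a connected subgraph and contains the center of each cell of Q.

Let Short(R,δ) be the set of edges of M[X_R] of Euclidean length at most δℓ(R). Contracting them leaves at most 2/δ edges of that tree. Put

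$$\delta_0=\varepsilon\theta,\qquad\delta_1=\frac{\varepsilon W}{(k+1)(\kappa+W)}.$$

By Lemma 4, 1/δ₁ = O_ε(h). Define two sets of edges of Γ.

- F₀ is the union of Short(R,δ₀) over all dense boxes R.
- F₁ is the union of Short(R,δ₁) over all upper boxes R of members of 𝒦.

**Lemma 5.** *Over the random shift, 𝔼[w(F₀ ∪ F₁)] = O(εW).*

*Proof.* For δ ≤ 1 we have

$$w(\mathrm{Short}(R,\delta))\le(\delta\ell(R))^{\alpha-1}\cdot2\ell(R)\le2\delta\,\ell(R)^\alpha .$$

On each of the k+1 levels of upper boxes of Q, the values ℓ(R)^α sum to at most ℓ(Q)^α. Thus w(F₁) ≤ 2δ₁(k+1)κ ≤ 2εW.

For F₀, we first enclose the heavy windows in a region that does not depend on the shift. Consider the *unshifted* dyadic squares B of side at least 1 with μ(B) ≥ θℓ(B)^α/4, and let ℬ be the maximal ones. They have disjoint interiors, so

$$\sum_{B\in\mathcal B}\ell(B)^\alpha\le8W/\theta.$$

A heavy window Q overlaps at most four unshifted dyadic squares of its own side, and one of them has μ-value at least μ(Q)/4. Hence some B ∈ ℬ satisfies ℓ(Q) ≤ ℓ(B) and Q ⊆ 3B, where 3B is the concentric square with three times the side.

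For a point x, put φ(x) = max(1, dist(x,P)). Let g(x) be the least power of two that is at least φ(x)/(6δ₀). Call x *exposed* if g(x) ≤ U and x is within distance 4φ(x) of a line of the shifted grid of spacing g(x). Since φ and g do not depend on the shift,

$$\Pr[x\text{ is exposed}]\le 2(8\varphi(x)+1)/g(x)\le108\,\delta_0.$$

Each edge of F₀ lies on the cross of a dense box R, and is a side of a leaf L ⊆ R with ℓ(L) ≤ δ₀ℓ(R). Let x lie in the concentric square of L with half the side. The leaf is empty or has side 1, and its parent contains a site. Therefore

$$\ell(L)/4\le\varphi(x)\le3\ell(L).$$

The cross of R lies on the grid of spacing ℓ(R)/2, and φ(x)/(6δ₀) ≤ ℓ(R)/2 ≤ U. So g(x) ≤ U, and the cross also lies on the grid of spacing g(x). Its distance from x is at most ℓ(L) ≤ 4φ(x). Thus x is exposed.

So at least a quarter of the area of L is exposed. Leaves have disjoint interiors and four sides each, which gives

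$$w(F_0)\le16\sum_{B\in\mathcal B}\ell(B)^{\alpha-2}\cdot\operatorname{area}\{x\in3B: x\text{ is exposed}\}.$$

Taking expectations yields 𝔼[w(F₀)] = O(δ₀W/θ) = O(εW). ∎

Let Γ₁ = Γ/(F₀ ∪ F₁). We use two properties of this planar graph.

**(P1)** Each vertex of Γ₁ lies in the image of at most one set X_R. Indeed, each contracted edge has both ends in a single X_R.

**(P2)** For heavy Q, the image of I_Q has unweighted diameter O(h/δ₀). For Q ∈ 𝒦, the image of Y_Q has unweighted diameter O(k/δ₁). Both bounds follow by walking from cross to cross along the quadtree, and both are O_ε(h).

### Contracting layers

Fix a plane embedding of Γ₁. Let V₁ be the vertices on the outer face, V₂ the vertices on the outer face after V₁ is deleted, and so on. Adjacent vertices lie in equal or consecutive layers.

Choose an integer m = O_ε(h), independent of the shift, such that εm exceeds both w(Γ)/W and one plus each diameter in (P2). This is possible by (4).

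Choose a residue i modulo m uniformly, and *select* the layers V_j with j ≡ i. Let F₂ be the set of edges of Γ₁ with both ends in the same selected layer. Put Γ₂ = Γ₁/F₂.

A heavy window Q is *intact* if the image of I_Q avoids the selected layers. A window Q ∈ 𝒦 is *intact* if the image of Y_Q avoids them.

**Lemma 6.** *Fix the shift. Then 𝔼[w(F₂)] ≤ εW, and each active window is intact with probability at least 1−ε. For every i, a tree decomposition of Γ₂ of width O(m) can be computed in polynomial time.*

*Proof.* Each edge belongs to F₂ for at most one residue. A vertex set of diameter D meets at most D+1 layers. These facts give the first two statements.

Let V_j be a selected layer, and let C be a component of the graph induced by the later layers. After the earlier layers are deleted, all of V_j is on the outer face and no vertex of C is. So C lies inside a cycle of Γ₁[V_j] that has no vertex of V_j in its interior. All neighbors of C lie on this cycle, which becomes a single vertex of Γ₂.

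It follows that each block of Γ₂ comes from at most m+1 consecutive layers. It is therefore a minor of an (m+1)-outerplanar graph. Apply (F4), and join the decompositions of the blocks at the cut vertices. ∎

## 6. A Steiner problem of logarithmic treewidth

We now build a digraph with node costs, called the *model*. It contains the vertices of Γ₂, at cost zero. We refer to such a vertex by the name of any vertex of Γ that maps to it.

For each uncontracted edge e of Γ, add an *edge node* of cost 2·7^α w(e), with arcs to and from both ends of e. Then add the following nodes, called *devices*. In each definition, s is the cell side of the window concerned.

**For broadcast and strong connectivity:**

- For each dense box R, add a *distributor* of cost zero. It has arcs to the distributors of the child boxes of R. If ℓ(R) = 2, it has arcs to the sites in R instead.
- For each active window Q, each cell S₀ of Q and each nonempty set 𝒮 of cells of Q, add a *transmitter* of cost
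$$\Big(2s+\max_{S\in\mathcal S}|z(S_0)z(S)|\Big)^\alpha.$$
It has an arc from z(S₀) and an arc to z(S) for each S ∈ 𝒮. If Q is heavy, it also has an arc to the distributor of each S ∈ 𝒮.

**For symmetric connectivity:**

- For each active window Q and each tree τ on at least two of its cells, add a *hub* of cost
$$\sum_{S\in V(\tau)}\Big(2s+\max_{SS'\in E(\tau)}|z(S)z(S')|\Big)^\alpha.$$
It has arcs to and from z(S) for each S ∈ V(τ).

The *support* of the distributor of R is the image of X_R in Γ₁. The support of a transmitter or hub of Q is the image of Y_Q. Finally, **delete every device whose support meets a selected layer**. An intact window keeps all its transmitters or hubs. An intact heavy window also keeps all distributors inside it.

A *solution* of the model is a node set containing all sites, in whose induced subgraph p₀ reaches every site. For strong connectivity, every site must also reach p₀. The model has polynomial size. It has a solution because Γ is connected.

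**Lemma 7.** *A tree decomposition of width O_ε(log n) of the model's underlying graph can be computed in polynomial time.*

*Proof.* Start with the decomposition of Γ₂ from Lemma 6. The support of each remaining device is connected and is unaffected by contracting F₂. Add the device to every bag that meets its support. These bags form a subtree.

Two adjacent devices have intersecting or adjacent supports. A vertex of Γ₂ adjacent to a device lies in its support or is adjacent to it. So the ends of every arc at a device share a bag. For each edge node, attach a new bag containing it and its ends.

Each set X_R contributes to the supports of at most one distributor and of the transmitters or hubs of at most k+1 windows. Each window has O_ε(1) of these. By (P1), each vertex thus lies in O_ε(1) remaining supports. The width is O_ε(m) = O_ε(log n). ∎

**Lemma 8.** *A model solution of cost C yields, in polynomial time, a feasible range assignment of cost at most C + 2·7^α w(F₀ ∪ F₁ ∪ F₂).*

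*Proof.* Start with all ranges zero and raise them as follows.

- For each edge uv of Γ that was contracted or whose edge node is chosen, install the link π(u)π(v).
- For each chosen transmitter, raise the range of π(z(S₀)) to at least 2s + max_{S∈𝒮}|z(S₀)z(S)|.
- For each chosen hub and each S ∈ V(τ), raise the range of π(z(S)) to at least 2s + max_{SS′∈E(τ)}|z(S)z(S′)|.

The cost bound follows from Lemma 2(c).

If two vertices of Γ are identified in Γ₂, or are joined through a chosen edge node, then their π-images are connected by installed links.

For a cell S, the site π(z(S)) and all sites of S are within s/√2 of z(S). Hence, for a chosen transmitter, π(z(S₀)) directly reaches π(z(S)) and all sites of S, for every S ∈ 𝒮. This accounts for every passage through the transmitter, including those that continue through distributors. For a chosen hub, each edge SS′ of τ gives a two-way link between π(z(S)) and π(z(S′)), unless these sites coincide.

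Every path between sites in the model solution therefore gives a path between the same sites in the network. In the symmetric case, this path uses only two-way links. ∎

## 7. The model has a cheap solution

**Lemma 9.** *Over the random shift and residue, the expected optimum of the model is at most (1+O(ε))OPT.*

*Proof.* Fix the pieces of Lemma 1 before making the random choices. We serve each piece using devices, paths of Γ, and auxiliary two-way links. At the end, we replace the links by paths of H.

For a piece with site set A, scale r and cost c, let ℓ be the power of two with Kr/ε ≤ ℓ < 2Kr/ε. Then ℓ ≤ ℓ_max.

**Tiny pieces.** If ℓ ≤ 2^k, then r ≤ 2^k and c ≤ K/θ. Connect A by links of weight at most 6c. By (2), these links have total weight O(εW) over all such pieces.

For every other piece, s = 2^{−k}ℓ satisfies

$$2\le s\le\varepsilon r/K. \tag{5}$$

**Failed pieces.** Since diam A ≤ Kr, the shifted grid of spacing ℓ separates A with probability at most 2(Kr+1)/ℓ ≤ 4ε. If it does not, then A lies in a window Q of side ℓ. If Q is heavy, put Q′ = Q. Otherwise let Q′ be a member of 𝒦 similar to Q. The choice of Q′ depends only on the shift.

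The piece *fails* if A is separated or Q′ is not intact. By Lemma 6, this has probability at most 5ε. In that event, connect A by links of weight at most 6c. Over all pieces, the expected weight of these links is O(ε)OPT.

**Ports.** Now consider a piece that does not fail. For a cell S of Q, let S′ be the corresponding cell of Q′. *Opening the port S* means adding three things:

- links connecting all sites of S, of weight O(s^α) by (F1);
- a path of links from rep(S) to rep(S′), of weight O(s^α) by similarity and Lemma 2(c), which is empty if Q′ = Q;
- a path in Γ from rep(S′) to z(S′) through I_{S′}, of weight at most 4s^α+1 by Lemma 2(a).

This connects every site of S with z(S′) in both directions, at weight O(s^α). There are three cases.

*Case 1: a disk piece with center p, where Q is heavy.* Let S₀ be the cell containing p, and let 𝒮 be the set of cells containing a site of A. Open the port S₀. Take the transmitter for (S₀,𝒮) and all distributors inside Q. Then p reaches A. The transmitter costs at most (r+4s)^α, and the distributors are free.

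*Case 2: a disk piece with center p, where Q is light.* Let D be the disk, and define S₀ and 𝒮 as in Case 1. Take the corresponding transmitter of Q′. Its cost is invariant under translation, so it is again at most (r+4s)^α.

Open the port S₀. Also open the port of each cell that contains a site of A within distance s of the boundary of D. These cells lie in an annulus of area O(rs), so there are O(r/s) of them. Finally, add as links all edges of T with an endpoint in Q. Since Q is light, their total weight is less than s^α. In particular, each is shorter than s.

To see that p reaches a given q ∈ A, follow the path in T from q to p. If it stays in A, all its edges have been added. Otherwise, let u be the last site before the path first leaves A. The next edge is shorter than s and leaves D, so u is within distance s of the boundary of D. Its port is therefore open, and p reaches u through the transmitter. The added edges of T connect u to q.

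*Case 3: a tree piece.* Identify the sites of A that lie in the same cell, and take a spanning tree τ of the resulting connected graph on cells. It has at least two vertices because r > √2·s. Take the corresponding hub of Q′, and open the at most K ports of these cells. This serves the piece.

Each edge of τ at a cell S comes from an edge of the piece at some site p ∈ S. So the hub costs at most

$$\sum_{p\in A}(r_p+4s)^\alpha\le c+O(Ksr^{\alpha-1}).$$

**Total cost.** By (5), in each of the three cases the devices cost at most (1+O(ε))c. The links and paths have weight O((K+r/s)s^α) = O(εr^α) = O(εc).

Let E be the set of all auxiliary links, including those for tiny and failed pieces. By Lemma 3, we can replace E by a subgraph of H ⊆ Γ of weight O(w(E)+n). Any subgraph of Γ can be traversed in both directions in the model, at a cost of O(1) times its weight.

We have 𝔼[w(E)] = O(ε)OPT, and n = O(ε)OPT by (1) and (2). The resulting node set serves every piece, so it is a solution. Its expected cost is at most (1+O(ε))OPT. ∎

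## 8. Solving the model

Since the treewidth is logarithmic, we need a single-exponential algorithm. The next lemma is a routine application of the rank-based method [8]. See [19] for related treewidth algorithms for strong connectivity.

**Lemma 10.** *Given a tree decomposition of width b, an optimal solution of the model can be found in time 2^{O(b)} times a polynomial in the model's size.*

*Proof.* We treat strong connectivity. For the other two problems, omit the second arc set below.

Costs are nonnegative, so we may require the chosen node set Z to induce a strongly connected graph. This holds exactly when there are arc sets A⁺ and A⁻ within Z satisfying three conditions.

1. Each node of Z other than p₀ has exactly one incoming arc in A⁺, and p₀ has none.
2. Each node of Z other than p₀ has exactly one outgoing arc in A⁻, and p₀ has none.
3. Both (Z,A⁺) and (Z,A⁻) are connected as undirected graphs.

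Indeed, these conditions say that A⁺ and A⁻ are spanning arborescences directed out of and into p₀. Place A⁺ and A⁻ on two copies of Z, and identify the two copies of p₀. Condition 3 then says that this one undirected *doubled graph* is connected.

Add p₀ to every bag. Use a nice tree decomposition with root bag {p₀} in which each arc is introduced once. A partial solution specifies Z, A⁺ and A⁻ on the part processed so far. Its *state* records, for each node of the bag, whether it is in Z and whether it already has each of its two required arcs. There are 2^{O(b)} states. We also record the partition of the chosen bag copies into components of the doubled graph.

A node's cost is charged when it is forgotten. Discard a partial solution if it omits a site, exceeds a degree bound, forgets a chosen node that lacks a required arc, or has a component that no longer meets the bag.

Fix a state and a completion on the unprocessed part that is compatible with it. If that completion is valid for some partial solution with this state, then it induces a partition of the chosen bag copies. It is valid for exactly those partial solutions whose partition joins with this one to give a single block. So (F5) lets us retain only 2^{O(b)} partial solutions per state without changing the optimum.

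Introduce and forget steps extend each retained partial solution in O(1) ways. Join steps examine all compatible pairs, of which there are 2^{O(b)}. Applying (F5) after each step gives the stated running time. ∎

**Proof of the Theorem.** Enumerate all U² shifts and all m residues. There are polynomially many choices. For each, construct the model and solve it optimally. By Lemmas 7 and 10, this takes time

$$2^{O_\varepsilon(\log n)}\cdot\mathrm{poly}(n)=n^{O_\varepsilon(1)}.$$

Convert each solution to a feasible range assignment using Lemma 8, and return the cheapest.

By Lemmas 5, 6, 8 and 9, the average cost of these assignments is at most (1+O(ε))OPT + O(εW). By (1), this is (1+O(ε))OPT. The cheapest assignment costs no more than the average. Rescaling ε completes the proof. ∎
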